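\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sol}{\mathrm{Sol}_3}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\SL}{\widetilde{\mathrm{SL}}(2,\R)}

\begin{document}

\title{A Delaunay theorem without rotations in the Bianchi-Cartan-Vranceanu spaces and in $\Sol$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53A10, 53C30, 53C42}
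\keywords{Delaunay surfaces, constant mean curvature surfaces, BCV-spaces, metric Lie groups.}

\begin{abstract}
We extend Delaunay's classification of the unduloids to every metric Lie group $\R^2\rtimes_A\R$. These groups include the Heisenberg space, the Bianchi-Cartan-Vranceanu (BCV) metrics on $\SL$, and $\Sol$. For $2H>|\tr A|$ we consider the annuli of constant mean curvature $H$ that stay at bounded distance from the axis and cut the planes $\R^2\times\{y\}$ transversally, in curves of rotation index one. We prove that they are all periodic and that, up to translations, they form a single one-parameter family, parametrized by the flux. In general the mean curvature equation of these surfaces does not reduce to an ordinary differential equation. In $\Sol$ we remove the assumptions on transversality and topology for embedded surfaces of linear area growth, and obtain a theorem of Korevaar-Kusner-Solomon type.
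\end{abstract}

\maketitle

\section{Introduction and preliminaries}

The unduloids, discovered by Delaunay in 1841 \cite{De}, are the basic noncompact surfaces with constant mean curvature $H>0$ ($H$-surfaces) in $\R^3$. For fixed $H$ they form a one-parameter family of periodic annuli, which starts at the cylinder and ends when the necks pinch off. Korevaar, Kusner and Solomon \cite{KKS} showed that they are the only properly embedded $H$-annuli; see \cite{KKMS} for the hyperbolic space. Once a surface is known to lie at bounded distance from a line, the proof has two parts: Alexandrov reflection shows that it is rotational, and then an ordinary differential equation is integrated.

In the BCV-spaces the second part can be carried out for surfaces invariant under a one-parameter group. This was done in \cite{FMP} for the Heisenberg space $\Nil$. Caddeo, Onnis and Piu \cite{COP}, following do Carmo and Dajczer \cite{DD}, described the helicoidal $H$-surfaces of all the BCV-spaces by means of Bour's natural parameters. The first part was carried out by Mazet \cite{Maz} about a vertical geodesic of $\h^2\times\R$.

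Much less is known about an axis that admits no circle of rotations. Invariant tubes about the horizontal geodesics of the BCV-spaces are studied in \cite{FMP,Vr,Man}, and Vr\v{z}ina \cite{Vr} constructed invariant tubes in $\Sol$. In the products $\mathbb S^2\times\R$ and $\h^2\times\R$, Manzano and Torralbo \cite{MT1,MT2} obtained horizontal unduloids by a conjugate Plateau construction, which relies on mirror symmetries and on Daniel's sister correspondence. There are no mirror symmetries in $\Nil$ or $\SL$, and no sister correspondence is available in $\Sol$. To our knowledge, the corresponding family of unduloids has not been constructed or characterized in any of these three spaces, whereas their $H$-spheres are classified \cite{DM,MMPR}.

The aim of this paper is to construct and characterize this family in all the metric semidirect products $\R^2\rtimes_A\R$. This class contains every homogeneous manifold diffeomorphic to $\R^3$, except $\SL$ with a three-dimensional isometry group \cite{MP}.

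The paper is organized as follows. Section~\ref{s2} describes the spaces and the surfaces. In Section~\ref{s3} we use two commuting Killing fields to introduce natural parameters, in which the mean curvature equation has the form
$$(\text{increasing function of }k_Y)_Y+e^{-\alpha Y}(k_{\theta\theta}+k)=\text{given function}.$$
Wirtinger's inequality then takes the place of Alexandrov reflection, and yields a half-turn symmetry (Theorem~\ref{symmetry}). In Section~\ref{s4} we prove a compactness theorem and an oscillation theory of Sturm type for symmetric solutions; these take the place of the ordinary differential equation. Section~\ref{s5} contains the main result, Theorem~\ref{main}: for each $H>|\tr A|/2$, the transverse $H$-annuli at bounded distance from the axis form exactly one family of periodic surfaces, parametrized by the flux. Corollary~\ref{bcv} states it for the BCV-spaces. In Section~\ref{s6} we show that in $\Sol$ these surfaces and the spheres are the only connected properly embedded $H$-surfaces of linear area growth at bounded distance from the axis (Theorem~\ref{kks}).

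\section{Transverse annuli in BCV-spaces and in semidirect products}\label{s2}

For a real $2\times2$ matrix $A$, let $G_A$ be $\R^2\times\R$ with the product $(x,y)(x',y')=(x+e^{yA}x',y+y')$ and the left-invariant metric
$$|e^{-yA}dx|^2+dy^2 .$$
We put $\alpha=\tr A$, so that $\vol=e^{-\alpha y}dx_1\wedge dx_2\wedge dy$. The planes $\Pi_y=\R^2\times\{y\}$ have mean curvature $|\alpha|/2$, and the \emph{axis} $\Gamma=\{x=0\}$ is a geodesic orthogonal to them. Left translations are compositions of \emph{lateral translations} $(x,y)\mapsto(x+e,y)$, $e\in\R^2$, and of \emph{axial translations} $T_c(x,y)=(e^{cA}x,y+c)$. The \emph{half-turn} $\rho(x,y)=(-x,y)$ is also an isometry. We denote by $Z=Ax\cdot\partial_x+\partial_y$ the generator of $T_c$, and put $X=x\cdot\partial_x$.

\begin{ex}\label{ex1}
For $\kappa\le0$ and $A=\left(\begin{smallmatrix}\sqrt{-\kappa}&0\\2\tau&0\end{smallmatrix}\right)$, the group $G_A$ is the BCV-space with base curvature $\kappa$ and bundle curvature $\tau$. Here $\Gamma$ is a horizontal geodesic, and the $\Pi_y$ are vertical planes if $\kappa=0$ and horocylinders if $\kappa<0$. For $A=\operatorname{diag}(1,-1)$ we obtain $\Sol$.
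\end{ex}

Throughout the paper we assume that
$$2H>|\alpha|,$$
which in the BCV-spaces is the condition $4H^2+\kappa>0$. An $H$-surface $\Sigma$ is immersed, and is oriented by the unit normal $N$ with $\dv_\Sigma N=2H$. It is real analytic. We write
$$N=v\cdot\partial_x+\eta\,\partial_y,\qquad \xi_i=\langle N,\partial_{x_i}\rangle,\qquad u=\langle N,Z\rangle .$$
The functions $\xi_1,\xi_2,u$ are \emph{Jacobi fields}, that is, they lie in the kernel of the Jacobi operator $\mathcal L$. The vector $\xi=(\xi_1,\xi_2)$ vanishes exactly where $\Sigma$ is tangent to a plane $\Pi_y$.

A \emph{transverse annulus} is an $H$-surface $\Sigma\cong\mathbb S^1\times\R$ on which $y:\Sigma\to\R$ is a proper submersion, and whose slices $\{y=\text{const}\}$ are plane curves of rotation index $\pm1$. For instance, a properly embedded $H$-surface that meets every $\Pi_y$ transversally in a Jordan curve is a transverse annulus. A surface is \emph{cylindrically bounded} if it stays at bounded distance from $\Gamma$, that is, if $|e^{-yA}x|$ is bounded on it. A transverse annulus is \emph{symmetric} if $\rho$ induces an involution of it. This involution preserves $\eta$ and changes the sign of $\xi$, so it has no fixed points. We denote by $\D=\D(A)$ the set of symmetric transverse annuli.

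If $K$ is a Killing field, then on any surface of mean curvature $H'$, not necessarily constant,
\begin{equation}\label{noether}
d\big(\vol(N,K,\cdot)\big)=-2H'\langle K,N\rangle\,dA .
\end{equation}
Since $[X,Z]=0$ and $\dv X=2$, it follows that
\begin{equation}\label{fluxform}
d\big(\vol(N-HX,Z,\cdot)\big)=2(H-H')\,u\,dA .
\end{equation}
The \emph{flux} of a transverse annulus is
$$F(\Sigma)=\oint\vol(N-HX,Z,\cdot),$$
the integral being taken over a slice, oriented so that $\vol(N,\partial_y,\cdot)>0$. It depends neither on the slice nor on axial translations. Its first variation in the direction of a Jacobi field $w$ is, as usual, the Wronskian
\begin{equation}\label{dF}
dF(w)=\omega(u,w),\qquad \omega(w_1,w_2)=\oint(w_1\partial_\mu w_2-w_2\partial_\mu w_1)\,ds .
\end{equation}
Here $\mu$ is the upward conormal, and $\omega$ can be computed on any essential simple closed curve.

\section{Natural parameters and a symmetry theorem}\label{s3}

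Let
$$h(s)=2H\int_0^se^{\alpha r}\,dr,\qquad \sigma=\sqrt{1-h^2},$$
so that $h'=2H+\alpha h$. As $2H>|\alpha|$, the range of $h$ contains $[-1,1]$. On any $H$-surface we define the function $Y$ and, where $\xi\ne0$, the functions $R>0$ and $\theta\in\R/2\pi\mathbb Z$, by
$$\eta=h(y-Y),\qquad \xi=R\,n,\qquad n=(\cos\theta,\sin\theta).$$
Note that $Y-y$ is bounded. We also write $n'=(-\sin\theta,\cos\theta)$.

\begin{prop}\label{natural}
For every vector $V$ tangent to an $H$-surface,
\begin{equation}\label{conj}
(\xi_1d\xi_2-\xi_2d\xi_1)(N\times V)=-2He^{-\alpha Y}dY(V).
\end{equation}
On a transverse annulus, $(Y,\theta):\Sigma\to\R\times\R/2\pi\mathbb Z$ is a diffeomorphism.
\end{prop}

\begin{proof}
Let $K_i=\partial_{x_i}$ and write $\nabla_VK_i=r_i\times V$. These fields commute, so $r_1\times K_2=r_2\times K_1$. Let $B=\nabla N$, let $\mathsf JV=N\times V$, and let $E=\xi_1K_2-\xi_2K_1$. The tangent part of $K_1\times K_2$ is $\mathsf JE$, and $B\mathsf J+\mathsf JB=2H\mathsf J$. Hence
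$$\begin{aligned}
(\xi_1d\xi_2-\xi_2d\xi_1)(\mathsf JV)-V\langle N,K_1\times K_2\rangle
&=\langle(B\mathsf J+\mathsf JB)V,E\rangle+\langle r_1\times K_2-r_2\times K_1,\mathsf JV\rangle\\
&=-2H\langle V,K_1\times K_2\rangle .
\end{aligned}$$
This is \eqref{conj}, because $K_1\times K_2=e^{-\alpha y}\partial_y$ and
\begin{equation}\label{dW}
d(e^{-\alpha y}\eta)-2He^{-\alpha y}dy=-2He^{-\alpha Y}dY .
\end{equation}

On a transverse annulus $\xi_1d\xi_2-\xi_2d\xi_1=R^2d\theta$, so $\dv(R^{-2}e^{-\alpha Y}\nabla Y)=0$. Thus $Y$ has no local extrema, and its critical points are isolated and have negative index. Since $Y$ is proper, each regular level set is a single essential circle. By the Poincar\'e-Hopf theorem there are no critical points between two such circles. By \eqref{conj}, $\theta$ has nonzero derivative along each level circle, and its degree is the rotation index of the slices.
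\end{proof}

We call $(Y,\theta)$ the \emph{natural parameters}, and the curves $Y=\text{const}$ the \emph{parallels}. Put
$$L(y,\theta)=|e^{yA^{T}}n|,\qquad \Lambda=L+L_{\theta\theta}=e^{2\alpha y}L^{-3},$$
and consider the following functions of $(y,Y,\theta)$, in which $h$, $h'$ and $\sigma$ are evaluated at $r-Y$:
$$S=\int_Y^yL(r,\theta)\frac h\sigma\,dr,\qquad
P=S_Y=-\int_Y^yL(r,\theta)\frac{h'}{\sigma^3}\,dr,\qquad
\Phi=-\int_Y^y\Lambda(r,\theta)\frac{\sigma}{h'}\,dr .$$
They are $\pi$-periodic in $\theta$. Moreover $P_y<0$ and $\Phi_y<0$.

\begin{prop}\label{legendre}
On a transverse annulus, regard $k=n\cdot x+S(y,Y,\theta)$ as a function of $(Y,\theta)$. Then $k$ determines the immersion through
\begin{equation}\label{recover}
k_Y=P(y,Y,\theta),\qquad x=(k-S)\,n+(k_\theta-S_\theta)\,n',
\end{equation}
and it satisfies
\begin{equation}\label{pde}
\frac{d}{dY}\big(e^{-\alpha Y}\Phi\big)+e^{-\alpha Y}(k_{\theta\theta}+k)=e^{-\alpha Y}\frac{\Lambda(Y,\theta)}{2H},
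\end{equation}
where $d/dY$ is the derivative along the surface at fixed $\theta$.
\end{prop}

\begin{proof}
We have $R=\sigma/L$ and $v=\sigma(Ln+L_\theta n')$. The relation $\xi\cdot dx+\eta\,dy=0$ reads $n\cdot dx+S_y\,dy=0$. Therefore $dk=S_Y\,dY+(n'\cdot x+S_\theta)\,d\theta$, which gives \eqref{recover}.

For the lateral Killing fields, \eqref{noether} reads $d[e^{-\alpha y}(\eta\,dx-v\,dy)]=2He^{-\alpha y}dy\wedge dx$. By \eqref{dW} this is $h'\,dY\wedge dx+dv\wedge dy=0$. Regarding $v$ as a function of $(y,Y,\theta)$, we get $h'x_\theta=y_Yv_\theta-y_\theta v_Y$, whence
$$n'\cdot x_\theta=\frac{\sigma\Lambda}{h'}\,y_Y-\frac{hL_\theta}{\sigma}\,y_\theta=-\Phi_y\,y_Y-S_{\theta y}\,y_\theta .$$
It follows that $k_{\theta\theta}+k=S_{\theta\theta}+S-\Phi_yy_Y$. On the other hand, from $(\sigma/h')'=-h/\sigma-\alpha\sigma/h'$ we obtain $\Phi_Y-\alpha\Phi=\Lambda(Y,\theta)/2H-S_{\theta\theta}-S$. Adding the two identities gives \eqref{pde}.
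\end{proof}

\begin{rem}
In $\R^3$, the function $Y$ is the height on Bonnet's parallel surface of Gauss curvature $4H^2$, and $k-1/2H$ is the support function of its slices. In that case \eqref{pde} is the classical partial Legendre transform of a Monge-Amp\`ere equation. The use of support functions of the slices of a transverse annulus is also classical for minimal surfaces; compare \cite{Sh}.
\end{rem}

By a \emph{deviation} we mean either the difference $f=k_1-k_2$ for two transverse annuli, or the quotient $f=w/R$ for a Jacobi field $w$ on one of them. The second is the infinitesimal version of the first, since a variation with normal component $w$ has $\delta k=n\cdot\delta x+S_y\,\delta y=w/R$. By \eqref{recover} and \eqref{pde}, every deviation solves
\begin{equation}\label{linear}
(af_Y)_Y+e^{-\alpha Y}(f_{\theta\theta}+f)=0,
\end{equation}
where the smooth function $a>0$ is a mean value in $y$ of
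\begin{equation}\label{a}
e^{-\alpha Y}\,\frac{\Phi_y}{P_y}=\frac{e^{\alpha Y}\sigma^4}{4H^2L^4}.
\end{equation}
For Jacobi fields $a=e^{\alpha Y}R^4/4H^2$. Indeed, $\mathcal LR=R|\nabla\theta|^2$, and by \eqref{conj} the index form is
\begin{equation}\label{index}
Q(Rf)=\int_\Sigma R^2\big(|\nabla f|^2-|\nabla\theta|^2f^2\big)\,dA=2H\iint\big[af_Y^2+e^{-\alpha Y}(f_\theta^2-f^2)\big]\,d\theta\,dY .
\end{equation}

Let $g$ be the product of $f$ and the indicator function of a union of its nodal domains. Multiplying \eqref{linear} by $g$ we find
\begin{equation}\label{J}
J_g(Y):=\oint a\,g\,f_Y\,d\theta,\qquad J_g'=\oint\big[ag_Y^2+e^{-\alpha Y}(g_\theta^2-g^2)\big]\,d\theta .
\end{equation}

Extend $f$ and $a$ to homogeneous functions of $\xi$ of degrees $1$ and $-4$. When the surfaces are moved by $T_{-c}$, they become
$$f^c(Y,\xi)=f(Y+c,e^{-cA^T}\xi),\qquad a^c(Y,\xi)=e^{-\alpha c}\,a(Y+c,e^{-cA^T}\xi).$$
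If $\varphi$ is homogeneous of degree $-2$, then $\oint\varphi(Cn)\,d\theta=|\det C|^{-1}\oint\varphi(n)\,d\theta$. So $J_g$ and $\oint ag^2d\theta$ are merely shifted in $Y$. We put $\|f\|_c=\sup_{|Y|\le1}|f^c|$, and we call $f$ \emph{bounded} if $\sup_c\|f\|_c<\infty$. Since $h/\sigma$ is integrable, the difference for two cylindrically bounded annuli is bounded.

\begin{lem}\label{riccati}
If $f$ is bounded and $\oint(g_\theta^2-g^2)\,d\theta\ge0$ on every parallel, then $g_Y\equiv0$.
\end{lem}

\begin{proof}
By \eqref{a}, $a^c(0,\cdot)$ has a universal upper bound, so $\oint ag^2d\theta\le C$ on all parallels. By the Cauchy-Schwarz inequality and \eqref{J},
$$J_g^2\le C\oint ag_Y^2\,d\theta\le CJ_g' .$$
The only solution of this inequality defined on the whole line is $J_g\equiv0$.
\end{proof}

\begin{thm}\label{symmetry}
Every cylindrically bounded transverse annulus is a lateral translate of a symmetric one.
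\end{thm}

\begin{proof}
The function associated with $\rho(\Sigma)$ is $k(Y,\theta+\pi)$. So $f=k(Y,\theta)-k(Y,\theta+\pi)$ is a bounded deviation with mean zero on each parallel. By Wirtinger's inequality and Lemma~\ref{riccati}, $f_Y=0$. Then \eqref{linear} gives $f=e\cdot n$ for some $e\in\R^2$. The lateral translation by $-e/2$ subtracts $e\cdot n/2$ from $k$, and makes it $\pi$-periodic. The conclusion follows from \eqref{recover}.
\end{proof}

\section{Compactness and oscillation}\label{s4}

\subsection{Compactness}
On a symmetric annulus $\rho$ acts by $\theta\mapsto\theta+\pi$. If a domain $U$ is disjoint from $\rho(U)$, it meets the parallels in arcs of length at most $\pi$. By \eqref{index}, \emph{such a domain is stable}.

We give $\D$ the topology of smooth convergence on compact sets, in natural parameters.

\begin{prop}\label{compact}
Let $A_j\to A$ and $\Sigma_j\in\D(A_j)$. After passing to a subsequence, one of the following holds:
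\begin{enumerate}
\item $\Sigma_j$ converges to an element of $\D(A)$;
\item $F(\Sigma_j)>0$, $F(\Sigma_j)\to0$, and suitable dilations of $\Sigma_j$ about points of $\Gamma$ converge to a catenoid with axis $\Gamma$.
\end{enumerate}
The same is true for symmetric annuli with natural parameters defined only for $Y\in I_j$, provided the intervals $I_j$ exhaust $\R$.
\end{prop}

\begin{proof}
We consider points $p_j\in\Sigma_j$ with $Y(p_j)$ bounded. We take pointed limits after lateral translations, which do not change $Y$, $\xi$ or $\eta$.

\emph{Step 1: unbounded curvature.} Suppose that the second fundamental form is unbounded along such a sequence. After the usual choice of nearby points, dilations by factors $1/\varepsilon_j\to\infty$ converge to a complete nonflat minimal surface in $\R^3$. Its Gauss map omits $\pm\partial_y$, since $\xi\ne0$ on $\Sigma_j$ and a zero of nonzero degree would persist. It is injective, since in suitable coordinates on the sphere it is the limit of the injective maps $(Y,\theta)$. The catenoid and Enneper's surface are the only complete minimal surfaces with injective Gauss map \cite{Os}, and the latter omits only one point. So the limit is a catenoid with axis parallel to $\partial_y$.

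A whole slice of $\Sigma_j$ converges to the waist. This slice is symmetric, so $|x|=O(\varepsilon_j)$ on it. Hence $F(\Sigma_j)/\varepsilon_j$ tends to the length of the waist, and (2) holds.

From now on we assume bounded curvature on bounded ranges of $Y$. Then $(\Sigma_j,p_j)$ subconverges to a complete pointed $H$-surface $(M,p)$. The intrinsic distance $d_j$ from $p_j$ to $\rho(p_j)$ is bounded below by some $2r>0$; otherwise $\rho$ would fix the midpoint of the segment joining these points.

\emph{Step 2: $\xi_1$ and $\xi_2$ are linearly independent on $M$.} If not, we may assume $\xi_1\equiv0$, after rotating the coordinates $x$. Then $M$ is invariant under $\partial_{x_1}$, and $Y$ is constant by \eqref{conj}. Let $s$ be the arc length on the orbit space of the universal cover $\widetilde M$, and write $(dy/ds,\eta)=(\cos\phi,\sin\phi)$. From $\eta=h(y-Y)$ we get $d\phi/ds=2H+\alpha\sin\phi>0$. The invariant Jacobi field $\xi_2$ is the product of $\cos\phi$ and a nowhere vanishing function. So the index form is negative on some invariant function supported in $|\phi|<\pi$, and a slow cutoff in $x_1$ shows that $\widetilde M$ is unstable. Stability passes to covers \cite{FS}, so $M$ is unstable.

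The ball of radius $d_j/2$ about $p_j$ is stable; hence $d_j$ is bounded. The involutions therefore converge to an involution of $M$ without fixed points, induced by an ambient half-turn. It preserves $\eta$ and reverses $\xi_2$, so a lift to $\widetilde M$ acts by $\phi\mapsto(2m+1)\pi-\phi$ for some integer $m$. This lift maps one orbit to itself and reverses it. It thus has a fixed point, a contradiction.

\emph{Step 3: $\xi(p)\ne0$.} Suppose $\xi(p)=0$. Then $d\xi(p)\ne0$, since otherwise $M$ would have second order contact with a plane $\Pi_y$, and $2H=|\alpha|$. Also $d\xi(p)$ is not invertible, since otherwise the zero would persist on $\Sigma_j$. We may thus assume $d\xi_1(p)=0$ and $d\xi_2(p)\ne0$. Moving $p_j$ slightly, we may also assume $\theta(p_j)=0$ (the case $\theta(p_j)=\pi$ is the same). Parametrize the parallel through $p_j$ by arc length $s$. Then
\begin{equation}\label{speed}
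R\,\frac{d\theta}{ds}=|\cos\theta\,\nabla\xi_2-\sin\theta\,\nabla\xi_1|,\qquad R\le R(p_j)+C|s| .
\end{equation}
Given $\delta>0$, the norm in \eqref{speed} has a positive lower bound when $|\theta|\le\pi/2-\delta$, $|s|$ is small and $j$ is large. Since $R(p_j)\to0$ and $\int_0 ds/s$ diverges, there are $s_j^\pm\to0$ with $\theta(s_j^\pm)\to\pm\pi/2$.

When $\theta$ reaches $\theta(s_j^-)+\pi$, the parallel is close to $\rho(p_j)$. So the variation of $\theta$ tends to zero on the arc from $s_j^+$ to the first exit from the ball $B(p_j,r)$. On this arc $\theta\to\pi/2$, and the integral of the norm in \eqref{speed} tends to zero. It follows that every annulus about $p$ in $B(p,r)$ contains a point where $\xi_1=0$ and $\nabla\xi_1=0$. The singular zeros of a nontrivial Jacobi field are isolated, so this contradicts Step 2.

\emph{Step 4: conclusion.} By Steps 2 and 3, $Y$ is a nonconstant solution of $\dv(R^{-2}e^{-\alpha Y}\nabla Y)=0$ near $p$. A critical point would have negative index and would persist on $\Sigma_j$, so $\nabla Y(p)\ne0$. Consequently $R$, $|\nabla Y|$ and $|\nabla\theta|$ have positive lower bounds on bounded ranges of $Y$, uniformly in $j$. The parallels have bounded length and, being symmetric, stay at bounded distance from $\Gamma$. As $\nabla Y\perp\nabla\theta$, elliptic estimates give (1).
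\end{proof}

The axial translates of a fixed $\Sigma\in\D$ all have the same flux, so they form a relatively compact subset of $\D$. In particular $\Sigma$ is cylindrically bounded, $u$ is bounded, and bounded Jacobi fields give bounded deviations.

\begin{lem}\label{unstable}
No end of a surface $\Sigma\in\D$ is stable.
\end{lem}

\begin{proof}
Deform $\Sigma$ by $x\mapsto(1+t\chi(y))^{1/2}x$, where $\chi$ equals $1$ on a long interval $I$ in the end and is cut off over unit length. The algebraic volume is affine in $t$. Over $I$ the area element is multiplied by $[(1+t)(1-\eta^2)+(1+t)^2\eta^2]^{1/2}$, whose second derivative at $t=0$ is $-(1-\eta^2)^2/4$. By compactness, the second variation is at most $C-|I|/C$, with $C$ independent of $I$.
\end{proof}

\subsection{Oscillation}
In this subsection all surfaces belong to $\D$, and all deviations and Jacobi fields are \emph{even}, that is, $\pi$-periodic in $\theta$. Let $f\not\equiv0$ and let $g$ be as in \eqref{J}. If $g$ has a zero on a parallel, then by evenness the arcs on which $g\ne0$ have length at most $\pi$. Hence $\oint(g_\theta^2-g^2)\,d\theta\ge0$ on that parallel. Furthermore, $g_Y$ cannot vanish on a band of such parallels unless $g$ does. Indeed, $f$ would otherwise be a nonzero multiple of $\sin(\theta-\theta_0)$ on $[\theta_0,\theta_0+\pi]$, whereas $f_\theta$ is $\pi$-periodic. Thus:
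\begin{equation}\label{mono}
\begin{gathered}
\text{if $g\not\equiv0$ on a band, and $g$ has a zero on each of its parallels,}\\
\text{then $J_g$ is nondecreasing and nonconstant there.}
\end{gathered}
\end{equation}
We write $J^+$ and $J^-$ for $J_g$ with $g=\max(f,0)$ and $g=\min(f,0)$, and we consider the property
\begin{equation}\label{star}
J^+(Y)\,J^-(Y)\le0\qquad\text{for all }Y .
\end{equation}
It is preserved under local $C^1$ limits. We recall that a nontrivial solution of \eqref{linear} changes sign near each of its zeros.

\begin{lem}\label{nodal}
A nodal domain of $f$ contains a parallel if it is relatively compact, or if $f$ is bounded. If every nodal domain contains a parallel, then \eqref{star} holds, and the nodal set consists of disjoint essential simple closed curves on which $df\ne0$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{mono} and Lemma~\ref{riccati}.

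Suppose that every nodal domain contains a parallel. By connectedness, a nodal domain cannot cross a parallel contained in another one. So the nodal domains are linearly ordered, and by analyticity they form a locally finite family. Each zero of $f$ lies in a band bounded by parallels of two consecutive domains, $U$ below and $U'$ above, and this band meets no other domain. At a singular zero, $U$ and $U'$ would occupy at least four alternating sectors, which is impossible on a planar surface. A contractible nodal curve in the band, or a second essential one, would produce a third domain. So the nodal set in the band is one regular essential curve.

On a parallel meeting this curve, $J^+$ and $J^-$ are, in some order, the functions $J_g$ of $U$ and of $U'$. The first is nondecreasing from this parallel upwards, and eventually zero. So it is $\le0$. In the same way the second is $\ge0$. On all other parallels one of $J^\pm$ vanishes.
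\end{proof}

\begin{lem}\label{doubling}
If $f$ satisfies \eqref{star}, then $\sup_{|Y|\le\ell}|f|\le C\|f\|_0$, where $C$ depends only on $\ell$, on $\alpha$, and on upper and lower bounds for $a$ on $|Y|\le\ell+1$.
\end{lem}

\begin{proof}
Let $\delta>0$ be small and suppose $|f|\le1$ for $Y\in[c-\delta,c]$. Changing the sign of $f$ if necessary, we have $J^+(c+\delta)\le0$. Let $g=\max(f,0)$, and let $\chi(Y)$ increase linearly from $0$ to $1$ on $[c-\delta,c]$ and equal $1$ afterwards. Multiplying \eqref{linear} by $\chi^2g$ and integrating over $|Y-c|\le\delta$ gives
$$\iint a\,(\chi g)_Y^2\le\iint\big(a\chi'^2+e^{-\alpha Y}\chi^2\big)g^2 .$$
Since $\iint(\chi g)^2\le4\delta^2\iint(\chi g)_Y^2$, the function $g$ is bounded in $L^2$ on this band. Being a subsolution, it is bounded by a constant $C_1$ for $Y\in[c-\delta,c+3\delta/4]$. There $C_1-f$ is nonnegative and solves \eqref{linear} with a bounded right-hand side. The Harnack inequality then bounds $|f|$ for $Y\in[c,c+\delta/2]$. We iterate this step, and the analogous one downwards.
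\end{proof}

We say that a nonzero even Jacobi field is \emph{oscillating} if all its nodal domains are relatively compact.

\begin{lem}\label{osc}
A nonzero even Jacobi field $w$ is oscillating in each of the following cases:
\begin{enumerate}
\item $f=w/R$ satisfies \eqref{star};
\item $w$ is bounded;
\item $\Sigma$ is periodic and $w=w_1+y\,w_2$, where $w_1$ is bounded and $w_2$ is a nonzero periodic even Jacobi field.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that every parallel with $Y\ge Y_0$ contains a zero of $f$. By \eqref{mono}, both $J^+$ and $J^-$ are strictly increasing there. By \eqref{star}, after a change of sign, $J^+<0<J^-$ for $Y>Y_0$. Hence $J^+$ has a finite limit, while $\|f\|_c$ stays away from zero as $c\to\infty$. By Proposition~\ref{compact} and Lemma~\ref{doubling}, $f^c/\|f\|_c$ subconverges to a nonzero deviation. This limit has a zero on every parallel, and its $J^+$ is constant. This contradicts \eqref{mono}.

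So there are arbitrarily high parallels without zeros. A nodal domain that is unbounded above contains all the sufficiently high ones. By Lemma~\ref{nodal} it also contains the bands between them. Then $w$ has no zeros on an end, contrary to Lemma~\ref{unstable}. The lower end is treated in the same way.

(2) follows from (1) and Lemma~\ref{nodal}.

(3) By (2), there are periodic sequences of parallels on which $w_2>0$, and of parallels on which $w_2<0$. Far out in both ends, $w$ is therefore positive on some parallels and negative on others.
\end{proof}

\begin{lem}\label{wronskian}
Let $\mathcal B$ be a vector space of Jacobi fields whose nonzero elements are all oscillating. Then $\dim\mathcal B\le2$, and $\omega(w_1,w_2)\ne0$ for any independent $w_1,w_2\in\mathcal B$.
\end{lem}

\begin{proof}
Suppose that independent $w_1,w_2\in\mathcal B$ vanish at the same point $p$. By Lemma~\ref{nodal}, the nodal curve of $\cos t\,w_1+\sin t\,w_2$ through $p$ is regular, closed and essential. It therefore varies continuously with $t$. The side of this curve, upper or lower, on which the function is positive is then independent of $t$. Comparing $t=0$ and $t=\pi$ gives a contradiction. Hence $\dim\mathcal B\le2$.

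On a nodal curve of $w_1$, neither $w_2$ nor $\partial_\mu w_1$ vanishes. Computing $\omega$ on this curve gives $\omega(w_1,w_2)\ne0$.
\end{proof}

\section{A Delaunay type theorem}\label{s5}

An annulus is \emph{Alexandrov embedded} if it bounds an immersed solid cylinder with outer normal $N$.

\begin{thm}\label{main}
Let $A$ be any real $2\times2$ matrix and let $2H>|\tr A|$. There exist $F_0>0$ and a continuous family $D_t$, $0<t\le F_0$, of cylindrically bounded transverse annuli in $G_A$, with $F(D_t)=t$, having the following properties.
\begin{enumerate}
\item Each $D_t$ is symmetric and Alexandrov embedded.
\item $D_{F_0}$ is invariant under all axial translations. For $t<F_0$, the axial translations that preserve $D_t$ form an infinite cyclic group. As $t\to0$, the surfaces develop catenoidal necks.
\item Every cylindrically bounded transverse annulus of mean curvature $H$ is a left translate of exactly one $D_t$.
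\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{symmetry} it suffices to describe $\D$ up to axial translations. Note that a nontrivial lateral translation destroys the evenness of $k$.

We shall use the following remark twice. Let $\Sigma_j\ne\Sigma_j'$ be elements of $\D$ converging to the same $\Sigma$, and let $\varepsilon_j=\|k_j-k_j'\|_0$. By Lemmas~\ref{nodal} and~\ref{doubling}, a subsequence satisfies
\begin{equation}\label{limit}
(k_j-k_j')/\varepsilon_j\longrightarrow w/R,
\end{equation}
where $w$ is a nonzero even Jacobi field on $\Sigma$. Suppose that $\Sigma_j'$ can be moved within $\D$ so that $k_j'$ changes by $\varepsilon_j\widetilde w/R+o(\varepsilon_j)$ on compact sets. Then $(w-\widetilde w)/R$ is also a limit of deviations satisfying \eqref{star}. By Lemma~\ref{osc}, $w-\widetilde w$ is zero or oscillating.

\emph{Step 1: the tube.} Call a \emph{tube} an element of $\D$ with $u\equiv0$. The tubes of $G_{sA}$, $0\le s\le1$, are generated by centrally symmetric closed curves in $\Pi_0$ that solve a second order equation. The kernel of the linearized equation consists of the even Jacobi fields invariant under all $T_c$. Such a field cannot be oscillating, so by Lemma~\ref{osc} the kernel is trivial. The set of pairs $(s,\text{tube})$ is compact, because alternative (2) of Proposition~\ref{compact} is incompatible with $u\equiv0$. By the implicit function theorem, this set is a covering of $[0,1]$. For $s=0$ the only tube is the round cylinder. Hence $\D$ contains exactly one tube $D$. We put $F_0=F(D)$.

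\emph{Step 2: a neighbourhood of the tube.} Let $\mathcal B$ be the space of even Jacobi fields of polynomial growth on $D$. It is spanned by real parts of products of $e^{i\nu y}$, $\nu\in\R$, with polynomials in $y$ whose coefficients are invariant functions.

Consider the self-adjoint operator $e^{-i\nu y}\mathcal Le^{i\nu y}$ on even invariant functions. Its largest eigenvalue is positive for $\nu=0$, by Lemma~\ref{unstable}, and negative for large $\nu$. So it vanishes for some $\nu>0$, and $\mathcal B$ contains a plane $\mathcal B_0$ of periodic fields. By Lemmas~\ref{osc} and~\ref{wronskian}, there is no bounded field outside $\mathcal B_0$. For the same reason there is no field $w_1+yw_2$ with $w_1$ bounded and $0\ne w_2\in\mathcal B_0$. Thus $\mathcal B=\mathcal B_0$.

The equation for even normal graphs over $D$ is a translation invariant quasilinear elliptic equation on a cylinder. By the center manifold theorem \cite{Mi}, it has a locally translation invariant $C^3$ manifold of local solutions through $D$, with tangent space $\mathcal B$. On this manifold $F$ is a first integral of the translation flow. By \eqref{dF}, $D$ is a critical point of $F$, with Hessian $w\mapsto\omega(w,Zw)$. This form is definite by Lemma~\ref{wronskian}. So the orbits near $D$ are closed, and they fill a disc $\mathcal C\subset\D$ of periodic surfaces.

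We claim that $\mathcal C$ is a neighbourhood of $D$ in $\D$. Suppose $\Sigma_j\to D$ with $\Sigma_j\notin\mathcal C$. Choose two values of $(Y,\theta)$ at which evaluation is an isomorphism $\mathcal B\to\R^2$. Then choose $\Sigma_j'\in\mathcal C$, tending to $D$, with $k_j'=k_j$ at both. The field $w$ in \eqref{limit} vanishes at these two points, so $w\notin\mathcal B$. We can move $\Sigma_j'$ within $\mathcal C$ in any direction of $\mathcal B$. Hence all nonzero elements of $\mathcal B\oplus\R w$ are oscillating, contrary to Lemma~\ref{wronskian}.

\emph{Step 3: local uniqueness and periodicity.} Let $\Sigma\in\D\setminus\{D\}$. We claim that two elements of $\D$ that are close enough to $\Sigma$ and have the same flux differ by a small axial translation.

Otherwise, take sequences $\Sigma_j,\Sigma_j'\to\Sigma$ of counterexamples, and fix a value of $(Y,\theta)$ at which $u\ne0$. After axial translations tending to the identity, $k_j=k_j'$ at this point. So the field $w$ in \eqref{limit} is independent of $u$. By translating $\Sigma_j'$ we see that all nontrivial combinations of $w$ and $u$ are oscillating. Then $\omega(u,w)\ne0$ by Lemma~\ref{wronskian}. On the other hand, $F(\Sigma_j)=F(\Sigma_j')$ and \eqref{dF} give $\omega(u,w)=0$. This proves the claim.

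Now, for any $\Sigma\in\D$, a subsequence of the translates $T_j\Sigma$, $j\in\mathbb N$, converges. If the limit is $D$, some translate lies in $\mathcal C$. If not, two distinct terms of the subsequence differ by an axial translation of length less than one. In both cases $\Sigma$ is periodic.

\emph{Step 4: local existence.} Let $\Sigma\in\D\setminus\{D\}$ have period $\ell$. For an even $\ell$-periodic function $w$ of class $C^{2,1/2}$ and for $s\in\R$, both small, consider the immersion
$$\Sigma':\quad p\longmapsto T_{s\,y(p)}\exp_p\big(w(p)N(p)\big).$$
It is symmetric and has period $(1+s)\ell$. Let $H'$ be its mean curvature and $u'=\langle Z,N'\rangle$. Consider the map
$$(w,s,\lambda)\longmapsto\Big(H'-H-\lambda u',\ F(\Sigma'),\ \int wu\,dA\Big),$$
where $\lambda\in\R$, the flux is computed on a fixed curve, and the integral is over one period. By \eqref{fluxform}, the integral of $(H'-H)u'$ over a period of $\Sigma'$ is zero. Hence $\lambda=0$ whenever the first component vanishes, and the same holds for the linearized map.

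The differential at the origin is Fredholm of index zero. For an element of its kernel, $\widehat w=w+s\,y\,u$ is a Jacobi field with $\omega(u,\widehat w)=0$. By Lemmas~\ref{osc} and~\ref{wronskian}, $\widehat w$ is a multiple of $u$. So $s=0$, and then $w=0$. By the inverse function theorem, $\Sigma$ lies on a smooth curve of periodic elements of $\D$, parametrized by the flux.

\emph{Step 5: the global picture.} Let $\mathcal M$ be the quotient of $\D\setminus\{D\}$ by the axial translations. By Steps 3 and 4, $\mathcal M$ is a one-dimensional manifold and $F$ is a local coordinate on it. It is Hausdorff, because the periods are locally bounded. So $F$ maps each component homeomorphically onto an interval $(t_-,t_+)$.

As the flux increases to $t_+$, alternative (2) of Proposition~\ref{compact} cannot occur, so the surfaces subconverge in $\D$. The limit must be $D$, since otherwise the component could be continued. Thus $t_+=F_0$, and every component contains the connected image of $\mathcal C\setminus\{D\}$. Hence $\mathcal M$ has exactly one component. As the flux decreases to $t_-<F_0$, no subsequence can converge in $\D$. So alternative (2) occurs, and $t_-=0$. This proves the theorem, except for Alexandrov embeddedness.

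\emph{Step 6: Alexandrov embeddedness.} We use a standard continuity argument. Steps 1, 2 and 5 join $D_t$ to the round cylinder by a compact path of periodic $H$-annuli. Suppose that one of them bounds a periodic immersed solid cylinder $\Omega$. The width of the normal collar of $\partial\Omega$ in $\Omega$ is either the focal distance, or half the length $d$ of a geodesic that joins two boundary points orthogonally and is locally minimizing. In the second case the second variation of length gives $4H\le d\max|\mathrm{Ric}|$. So the collar has width bounded below uniformly along the path. By modifying $\Omega$ in the collar, we extend the property along the path in steps of fixed size.
\end{proof}

By Example~\ref{ex1} we obtain the following.

\begin{cor}\label{bcv}
Let $\Gamma$ be a horizontal geodesic of a BCV-space with $\kappa\le0$, and let $H>0$ satisfy $4H^2+\kappa>0$. Foliate the space by the vertical planes ($\kappa=0$), or by one of the two families of horocylinders ($\kappa<0$), orthogonal to $\Gamma$. Then, for every $\tau$, the transverse annuli of mean curvature $H$ at bounded distance from $\Gamma$ are, up to translations, the invariant tube and one family of periodic horizontal unduloids. There is exactly one unduloid for each flux strictly between zero and the flux of the tube.
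\end{cor}

\section{Embedded surfaces of constant mean curvature in $\Sol$}\label{s6}

In this section $A=\operatorname{diag}(a_1,a_2)$, so that the reflections in the planes $x_i=\text{const}$ are isometries. For $\Sol$ the condition $2H>|\alpha|$ is just $H>0$.

\begin{thm}\label{kks}
If $A$ is diagonal, the surfaces $D_t$ are embedded. Conversely, let $\Sigma$ be a connected, properly embedded, cylindrically bounded $H$-surface, of arbitrary topology, such that
$$\operatorname{Area}(\Sigma\cap\{|y|\le\ell\})=O(\ell)\qquad\text{as }\ell\to\infty .$$
Then $\Sigma$ is a sphere or a left translate of some $D_t$.
\end{thm}

The method of moving planes cannot be started here in the usual way: in $\Sol$, every plane $x_i=\text{const}$ meets every solid cylinder about $\Gamma$. We use an integral argument instead. It is an infinitesimal form of the continuous Steiner symmetrization of Brock \cite{Br}.

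\begin{proof}
On $D_t$, the bounded even deviation $k(Y,\theta)-k(Y,-\theta)$ vanishes for $\theta=0$. By Lemma~\ref{nodal} it vanishes identically. So $D_t$ is invariant under both reflections $x_i\mapsto-x_i$. Their four fixed curves $\theta\in\frac\pi2\mathbb Z$ are tangent to $\nabla y$, and cut each slice into four arcs. On each arc $\xi$ stays in an open quadrant, so the arc is strictly monotone in $x_1$ and $x_2$ and joins the two coordinate axes. The slice is therefore a Jordan curve.

Now let $\Sigma$ be as in the statement. Let $\Omega$ be the component of its complement that has bounded slices; in this proof $N$ is the outer normal of $\Omega$. Project along $\partial_{x_1}$ onto the $(x_2,y)$-plane, endowed with the quotient metric, and put $\lambda=e^{-a_1y}$. By analyticity, each line of projection meets $\Sigma$ in a finite set. The critical set $\{\xi_1=0\}$ of the projection consists of ordinary folds, apart from a discrete set. Its image is a locally finite union of points and analytic arcs.

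Over a regular value, $\Omega$ consists of finitely many chords $\varphi^-<x_1<\varphi^+$. At the ends of a chord, $N$ projects to
$$\nu^\pm=\Psi(\mp\lambda\nabla\varphi^\pm),\qquad \Psi(q)=q/\sqrt{1+|q|^2}.$$
The two ends have the same mean curvature, so $\dv(\lambda\nu^+)=\dv(\lambda\nu^-)$. Put $m=(\varphi^++\varphi^-)/2$ and
$$V=\sum_{\text{chords}}m\,\lambda\,(\nu^--\nu^+).$$
Since $\Psi$ is the $1$-Lipschitz gradient of a convex function, on the set of regular values
\begin{equation}\label{chords}
\dv V=\sum\langle\lambda\nabla m,\nu^--\nu^+\rangle\ge\frac12\sum|\nu^--\nu^+|^2 .
\end{equation}

We check that this inequality holds everywhere in the sense of distributions. As $V$ is locally bounded, it suffices to examine its jump at a generic point of an arc of critical values. Consider a maximal segment of $\overline\Omega$ over this point, with midpoint $\overline m$ and projected normals $\nu^\pm$ at its ends. A segment reduced to a point contributes nothing. Let $\mathbf n$ be the unit normal of the arc pointing to one of its sides. On that side the segment may split into several chords, and at each splitting point $N$ projects to $\mathbf n$. Let $m'\le\overline m\le m''$ be the limiting midpoints of the first and last chords. The contribution of these chords to $V$ tends to
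$$\overline m\,\lambda(\nu^--\nu^+)+\lambda(\overline m-m')(\mathbf n-\nu^-)+\lambda(m''-\overline m)(\mathbf n-\nu^+).$$
The first term is the same on both sides, and the other two have nonnegative product with $\mathbf n$. So the jump contributes a nonnegative measure to $\dv V$.

Let $J(y)$ be the flux of $V$ across the line at height $y$, and let $b(y)$ be the integral along this line of the number of chords. Cylindrical boundedness gives $|m\lambda|\le C$. By \eqref{chords}, $J$ is nondecreasing and $J^2\le C(1+b)J'$. The area bound gives $\int_{-\ell}^{\ell}b\,dy=O(\ell)$, so $\int dy/(1+b)$ diverges at both ends. It follows that $J\equiv0$. Hence $\nu^+=\nu^-$ and $\nabla m=0$ for every chord.

By analyticity, $\Sigma$ is symmetric in the plane $x_1=m$. Its slices are bounded, so $m$ is the same for all chords, and we may assume $m=0$. There is then at most one chord over each regular value. So $x_1\xi_1\ge0$ and, by the strong maximum principle, $x_1\xi_1>0$ wherever $x_1\ne0$. We argue in the same way with $x_2$. After a lateral translation, $\Sigma$ is thus invariant under $\rho$, and $\langle X,N\rangle>0$ off $\Gamma$.

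Let $I$ be the open interval $y(\Omega)$. A ray of $\Pi_y$ issuing from $\Gamma$ can only leave $\Omega$, and by symmetry $\Sigma$ can only meet $\Gamma$ orthogonally. So the slices of $\Omega$ are star-shaped discs about $\Gamma$, with transverse boundary. At a finite endpoint of $I$, the surface closes up at a point of $\Gamma$. If $I$ is bounded, $\Sigma$ is a sphere. If $I=\R$, then $\Sigma\in\D$ and Theorem~\ref{main} applies.

Finally, suppose that $I$ is a half-line. Then $\Sigma$ is a disc, and its end has zero flux. The proof of Proposition~\ref{natural} gives natural parameters far out in the end. By Proposition~\ref{compact}, its axial translates subconverge to an element of $\D$ with zero flux. This contradicts Theorem~\ref{main}.
\end{proof}

\begin{ex}
For $A=0$ the $D_t$ are Delaunay's unduloids, and $F_0=\pi/2H$. For $A=\operatorname{diag}(1,0)$, Theorem~\ref{kks} shows that the horizontal unduloids of $\h^2\times\R$, which are periodic and embedded \cite{MT2}, belong to the family $D_t$.
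\end{ex}

\begin{rem}
Two questions are not answered here for a general matrix $A$, and in particular for the BCV-spaces with $\tau\ne0$. We have not shown that the $D_t$ are embedded, rather than Alexandrov embedded. Nor have we removed the transversality assumption: without it, $(Y,\theta)$ has several sheets and Wirtinger's inequality does not apply. For the same reason, the method does not settle the Alexandrov problem for compact surfaces in $\Nil$.
\end{rem}

\end{document}
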